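\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,cite}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Rigidity of sheared and stratified currents in 3D]{Localized waves on sheared and stratified currents:\\ rigidity in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady three-dimensional Euler flows that approach a horizontal current at infinity. For a homogeneous fluid we prove that a current whose speed is constant on no interval of heights carries no localized wave. This holds in the whole space, in a channel, and below a free surface with or without surface tension. Neither smallness, nor symmetry, nor the absence of stagnation points is required. We also determine exactly which unidirectional currents in $\R^3$ admit a localized steady disturbance. For stratified fluids with any number of layers, without surface tension and without stagnation, we show that a solitary wave cannot fade away at even one end of its crest. The proofs rest on Rellich identities for rotational flows.
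\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}\label{S1}

A solitary wave is a disturbance of a current which travels without change of shape and dies out far from its centre. In two dimensions such waves exist on sheared and on stratified currents \cite{Wh13,CWW18}, and also between rigid walls \cite{MSW23}. We ask whether they exist in three dimensions, when the disturbance has to die out in every horizontal direction.

We begin with a homogeneous ideal fluid of unit density. Points of $\R^3$ are written as $(x,z)$, where $x=(x_1,x_2)$ is the horizontal variable. In a frame that moves with the wave, the velocity $v$ and the deviation $p$ of the pressure from its hydrostatic value satisfy
\begin{subequations}\label{P}
\begin{equation}\label{P1}
\left\{
\begin{array}{rcll}
(v\cdot\nabla)v+\nabla p&=&0&\text{in $\Omega$,}\\[0.5ex]
\dv v&=&0&\text{in $\Omega$,}\\[0.5ex]
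v\cdot\nu&=&0&\text{on $\p\Omega$,}
\end{array}
\right.
\end{equation}
where $\nu$ is the outward normal. Let $I:=(h_-,h_+)$ with $-\infty\leq h_-<h_+\leq\infty$. In the \emph{rigid case} the fluid occupies $\Omega=\R^2\times I$, which is a channel, a half-space, or $\R^3$. In the \emph{free surface case} we have $h_+=0$ and $\Omega=[h_-<z<\eta(x)]$, where the unknown function $\eta>h_-$ satisfies
\begin{equation}\label{P2}
p=g\eta-\sigma\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}\qquad\text{on $[z=\eta(x)]$.}
\end{equation}
\end{subequations}
Here $g>0$ is the gravitational acceleration and $\sigma\geq0$ is the coefficient of surface tension. We write $\omega:=\rot v$.

A \emph{current} is a vector field $V=(V_1(z),V_2(z),0)$ of class $C^1(\R)$. Every current gives the trivial solution $v=V$, $p=0$, $\eta=0$. We call a solution $(v,p)\in C^1(\ov\Omega)$ to \eqref{P} \emph{localized} if $v-V$ is bounded,
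\begin{equation}\label{L1}
|v-V|+|\omega-\rot V|+|p|\to0\qquad\text{as $|x|\to\infty$, uniformly in $z$,}
\end{equation}
and if, on each of the sets $\Omega\cap[|z|<L]$ with $L>0$,
\begin{equation}\label{L2}
|v-V|+|p|\quad\text{belongs to $L_2$, or is $O(|x|^{-\lambda})$ for some $\lambda>1/2$.}
\end{equation}
In the free surface case we also require that $\eta\in C^2(\R^2)$ vanishes at infinity and that $\eta$ and $\sigma\nabla\eta$ are square integrable. When $I$ is bounded, all these conditions follow from $v-V\in H^3(\Omega)$ and $\eta\in H^4(\R^2)$, cf. Remark~\ref{R:Sob}.

For irrotational water waves the question has a long history, see the survey \cite{H22}. When $\sigma>0$, fully localized waves were constructed in \cite{GS08,BGSW13,BGW18}. When $\sigma=0$, Craig \cite{Cr02} excluded waves of one sign, and further restrictions in deep water were found in \cite{Hu15,Wh18}. Very recently, Lokharu and Nilsson \cite{LN26} settled this classical problem by showing that fully localized gravity waves exist neither in finite nor in infinite depth.

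Much less is known in the presence of vorticity. Groves and Wahl\'en \cite{GW25} constructed fully localized waves with strong surface tension on Beltrami currents, which turn with depth while keeping their speed. The rigidity theorems for three-dimensional waves assume that the vorticity is constant \cite{Co11,Wa14,CFWW22}, or concern the leading order of small symmetric doubly periodic waves \cite{SVWW25}. Without a free surface, Hamel and Nadirashvili \cite{HN17} proved that planar flows in a strip which stay away from stagnation are shear flows. In $\R^3$ there are Liouville theorems for decaying Beltrami fields \cite{Na14,CC15}. On the other hand, uniform currents carry vortex rings \cite{FB74}, and the state of rest has smooth steady perturbations with compact support \cite{Ga19}. To our knowledge, the existence of localized three-dimensional waves on a general current has remained open, even for plane Couette and Poiseuille flow between rigid walls.

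Our first aim is to answer this question for a homogeneous fluid. Our method is related to the argument by which Matioc \cite[Theorem~3.5]{Ma18}, in the tradition of \cite{Re40,Ve84}, solves the implicit equation for the vortex sheet strength in the Muskat problem. If $v$ is solenoidal and irrotational and $E$ is a constant vector, then the Rellich field
\begin{equation}\label{RF}
2(v\cdot E)v-|v|^2E
\end{equation}
is solenoidal. In \cite{Ma18} this fact is integrated over each of the two fluid phases, and the resulting identities are combined so that a term without sign drops out. For rotational flows the divergence of \eqref{RF} contains the defect $2(\omega\times v)\cdot E$. We remove it by choosing $E=\omega$. The resulting identity says that the time integral of the kinetic energy of a particle, measured relative to the current, is the same for all particles on a vortex line. In a sheared current the vortex lines extend to lateral infinity, where this integral has to be small.

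The condition that we impose on the current is
\begin{equation}\label{V}
\begin{gathered}
\text{$V$ is not constant on $I$, and on every interval in $I$ on which $|V|$ is constant,}\\
\text{$V$ is a nonzero constant vector.}
\end{gathered}
\end{equation}
Intervals are always understood to have positive length. Thus \eqref{V} holds whenever the speed $|V|$ is constant on no interval. Our first main result reads as follows.

\begin{thm}[Rigidity: homogeneous fluids]\label{MT1}
Assume \eqref{V}. In the rigid case, and in the free surface case with any $\sigma\geq0$, every localized solution to \eqref{P} is trivial.
\end{thm}

The disturbance may be of any size, the current may have critical layers, and nothing is assumed about stagnation points or closed streamlines. For a real-analytic current, \eqref{V} fails only if $|V|$ is constant, that is, if $V\times\rot V=0$. Among such currents the Beltrami property used in \cite{GW25} is therefore necessary for the existence of localized waves. Moreover, the gravity-capillary waves of \cite{GS08,BGSW13,BGW18} do not persist as localized solutions under a unidirectional shear, however weak. Theorem~\ref{MT1} does not decide the case of currents that turn at constant speed on only a part of $I$, although Theorem~\ref{T:B} below confines any disturbance to the heights where the speed is locally constant. For unidirectional currents in the whole space the answer is complete.

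\begin{cor}\label{MC}
Let $\Omega=\R^3$ and $V=U(z)e_1$ with $U\in C^1(\R)$. Problem \eqref{P1} has a nontrivial localized solution if and only if $U$ is constant or vanishes on an interval.
\end{cor}

The mechanism behind Theorem~\ref{MT1} has classical antecedents. Darwin \cite{Da53} related the drift of particles in a potential flow to the kinetic energy of the flow. Hawthorne and Martin \cite{HM55} and Lighthill \cite{Li56} used the drift to compute, to first order in the shear, the vorticity that trails behind a body in a weakly sheared stream. That $v$ and $\omega$ commute and span the level surfaces of the Bernoulli function is the basis of Arnold's structure theorem \cite[Chapter~II]{AK98}. Our contribution is to turn these observations into an exact obstruction, valid for arbitrary shear and amplitude.

Our second aim is to treat stratified fluids. There the vorticity is no longer transported by the flow, and a different choice of $E$ is needed. We allow both continuous stratification and sharp interfaces. Let $N\geq1$ and $-\infty\leq h_0<h_1<\dots<h_N\leq\infty$, and consider the layers
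\[
\Omega_j:=[h_{j-1}+\eta_{j-1}(x)<z<h_j+\eta_j(x)],\qquad 1\leq j\leq N.
\]
The functions $\eta_j\in C^1(\R^2)$ are bounded, $\eta_0=0$, and $h_{j-1}+\eta_{j-1}<h_j+\eta_j$. The velocity $v$, the density $\rho$, and the pressure $P$ belong to $C^1(\ov{\Omega_j})$ for each $j$ and satisfy
\begin{equation}\label{S}
\left\{
\begin{array}{ll}
\rho(v\cdot\nabla)v+\nabla P=-g\rho e_3,\quad \dv v=0,\quad v\cdot\nabla\rho=0&\text{in $\Omega_j$,}\\[0.5ex]
v\cdot\nu=0&\text{on $\p\Omega_j$,}\\[0.5ex]
\text{$P$ is continuous across $[z=h_j+\eta_j(x)]$}&\text{for $1\leq j<N$.}
\end{array}
\right.
\end{equation}
At the top, either $\eta_N=0$ (a rigid lid, or no boundary if $h_N=\infty$), or $h_N<\infty$ and $P=0$ on the free surface $[z=h_N+\eta_N(x)]$.

The undisturbed state of the layer $\Omega_j$ is described by functions $U_j,\ov\rho_j,\ov P_j\in C^1(\R)$ of $z$. We assume that $U_j$ and $U_j'$ are bounded, that $\ov\rho_j$ is nonincreasing and lies between two positive constants, and that $\ov P_j'=-g\ov\rho_j$. The size of the disturbance in $\Omega_j$ is measured by
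\[
d:=|v-U_je_1|+|\rho-\ov\rho_j|+|P-\ov P_j|.
\]
We call the solution a \emph{solitary wave} if $\eta_j\to0$ as $|x_1|\to\infty$, uniformly in $x_2$, and if
\begin{equation}\label{SD}
d+|\nabla(v-U_je_1)|\leq C(1+|x_1|)^{-1-\e}(1+|z|)^{-1/2-\e}\qquad\text{in $\Omega_j$, $1\leq j\leq N$,}
\end{equation}
for some $C,\e>0$. The last factor matters only if the fluid is vertically unbounded. This definition asks for no decay in the direction $x_2$ of the crest.

\begin{thm}[Rigidity: stratified fluids]\label{MT2}
Consider a solitary wave solution to \eqref{S} with $\inf|v_1|>0$. If
\begin{equation}\label{FA}
d\to0\qquad\text{as $x_2\to+\infty$, uniformly in $(x_1,z)$,}
\end{equation}
then $d=0$ and $\eta_j=0$ for all $j$.
\end{thm}

In particular, there are no fully localized surface, interfacial, or internal gravity waves without stagnation which decay, together with the velocity gradient, like $|(x,z)|^{-\lambda}$, where $\lambda>1$ in finite depth and $\lambda>3/2$ in infinite depth. These are the thresholds for square integrability. Two-dimensional solitary waves show that \eqref{FA} cannot be omitted, and vortex rings show the same for the condition $\inf|v_1|>0$.

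The proof resembles the argument in \cite{Ma18}: we write an identity in each phase, let the interface terms cancel, and eliminate the remaining term without sign by means of a second identity. For one irrotational layer, our two identities play the roles of the anisotropic identity and the kinetic energy identity in \cite{LN26}. Anisotropic scalings were used earlier for the KP-II equation in \cite{dBS97}. Since Theorem~\ref{MT2} assumes a rate in $x_1$ and the absence of stagnation, we do not claim that it contains the theorem of \cite{LN26}. It goes beyond that work by admitting vorticity, stratification, and interfaces, and by requiring decay at only one end of the crest, with no rate and no bound on the total energy.

\section{Rellich identities for rotational flows}\label{S2}

If $v$ and $E$ are solenoidal $C^1$-fields, then $(v\cdot\nabla)v=\nabla|v|^2/2+\omega\times v$ gives
\begin{equation}\label{RI}
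\dv\big(2(v\cdot E)v-|v|^2E\big)=2(\omega\times v)\cdot E+2v\cdot(v\cdot\nabla)E.
\end{equation}
For a smooth steady Euler flow of a homogeneous fluid we have $(v\cdot\nabla)\omega=(\omega\cdot\nabla)v$. With $E=\omega$, the right-hand side of \eqref{RI} then equals $\dv(|v|^2\omega)$. The same relation shows that $(c\cdot\omega)v-(c\cdot v)\omega$ is solenoidal for every $c\in\R^3$, and we arrive at
\begin{equation}\label{RV}
\dv\Big(\big((v-2c)\cdot\omega\big)v-|v-c|^2\omega\Big)=0.
\end{equation}
In this section we establish an integrated form of \eqref{RV} for $C^1$-solutions, and then a version of \eqref{RI} for layered fluids. We first check that streamlines, that is integral curves of $v$, exist for all times.

\begin{lemma}\label{L:glob}
For a localized solution to \eqref{P}, every streamline in $\Omega$ is defined for all $t\in\R$. The same holds in each layer $\Omega_j$ for a solitary wave solution to \eqref{S}.
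\end{lemma}

\begin{proof}
The component $v_3$ is bounded, and $v$ is bounded wherever $z$ is. Hence a streamline is bounded on bounded time intervals. Let $[z=f(x)]$ be a component of the boundary. The derivative of $z-f(x)$ along the streamline is $v_3-(v_1,v_2)\cdot\nabla f$. This function vanishes for $z=f(x)$, so on bounded sets its modulus is at most $C|z-f(x)|$. By Gronwall's inequality the boundary is not reached in finite time.
\end{proof}

\paragraph{\bf The vorticity as a multiplier}
Let $\Omega\subset\R^3$ be any open set, and let $(v,p)\in C^1(\Omega)$ solve the first two equations of \eqref{P1}. We call this solution \emph{complete} if all its streamlines are defined for all times. The flow maps $\Phi_t:\Omega\to\Omega$ are then volume preserving $C^1$-diffeomorphisms. The Bernoulli function $B:=|v|^2/2+p$ satisfies
\begin{equation}\label{Ber}
\nabla B=v\times\omega,
\end{equation}
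so it is constant along the integral curves of both $v$ and $\omega$. We need Cauchy's classical formula, and we include the proof because $\omega$ is merely continuous.

\begin{lemma}\label{L:Cau}
For a complete solution we have $\omega\circ\Phi_t=D\Phi_t\,\omega$ for all $t\in\R$.
\end{lemma}

\begin{proof}
The Euler equations and the relation $\p_tD\Phi_t=(Dv\circ\Phi_t)D\Phi_t$ give
\[
\p_t\sum_{i=1}^3(v_i\circ\Phi_t)\nabla\Phi_t^i=\nabla\big[(|v|^2/2-p)\circ\Phi_t\big].
\]
Hence $\sum_i(v_i\circ\Phi_t)\nabla\Phi_t^i-v$ is a gradient. For $C^1$-functions $f_1,f_2$ we have $\rot(f_1\nabla f_2)=\nabla f_1\times\nabla f_2$ in the sense of distributions. Therefore
\[
\omega=\sum_{i,k=1}^3(\p_kv_i\circ\Phi_t)\,\nabla\Phi_t^k\times\nabla\Phi_t^i=(\det D\Phi_t)(D\Phi_t)^{-1}(\omega\circ\Phi_t),
\]
and $\det D\Phi_t=1$.
\end{proof}

\begin{prop}\label{P:K}
Let $(v,p)$ be a complete solution, let $\gamma\in C^1([s_1,s_2],\Omega)$ satisfy $\gamma'=\omega(\gamma)$, and set $X(t,s):=\Phi_t(\gamma(s))$. Then:
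\begin{itemize}
\item[$(i)$] $X$ is of class $C^1$, $\p_tX=v(X)$, $\p_sX=\omega(X)$, and $B(X)$ is constant.
\item[$(ii)$] Assume that there are $c,w\in\R^3$ such that $v(X)\to c$ and $\omega(X)\to w$ as $|t|\to\infty$, uniformly in $s$. Then
\begin{equation}\label{K}
K(s):=\int_\R|v(X(t,s))-c|^2\,dt\in[0,\infty]
\end{equation}
does not depend on $s$.
\end{itemize}
\end{prop}

\begin{proof}
Assertion $(i)$ follows from Lemma~\ref{L:Cau} and \eqref{Ber}. To prove $(ii)$, set
\[
q:=(v(X)-2c)\cdot\p_sX.
\]
The variational equation reads $\p_t\p_sX=\p_s[v(X)]$. Since $B(X)$ is constant, we also have
\[
\p_t[v(X)]\cdot\p_sX=-\p_s[p(X)]=v(X)\cdot\p_s[v(X)].
\]
Consequently,
\[
\p_tq=2(v(X)-c)\cdot\p_s[v(X)]=\p_s|v(X)-c|^2,
\]
which is \eqref{RV} in the coordinates $(t,s)$. For $s',s''\in[s_1,s_2]$ and $T>0$ we get
\[
\int_{-T}^T|v(X(t,s''))-c|^2\,dt=\int_{-T}^T|v(X(t,s'))-c|^2\,dt+\int_{s'}^{s''}\big(q(T,s)-q(-T,s)\big)\,ds.
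\]
Because $\p_sX=\omega(X)$, both $q(T,\cdot)$ and $q(-T,\cdot)$ converge uniformly to $-c\cdot w$ as $T\to\infty$. Thus $K(s'')=K(s')$.
\end{proof}

\paragraph{\bf Horizontal multipliers in layered fluids}
For a potential flow of unit density without gravity one may take $P=-|v|^2/2$, and \eqref{RF} is then twice the field $\rho(v\cdot E)v+PE$. The latter form is the appropriate one for \eqref{S}, since its normal component is continuous across the interfaces.

\begin{lemma}\label{L:lay}
Let $(v,\rho,P)$ solve \eqref{S} with either of the two conditions at the top. If $E\in C_0^\infty(\R^3,\R^3)$ satisfies $\dv E=0$ and $E_3=0$, then
\[
\sum_{j=1}^N\int_{\Omega_j}\rho\,v\cdot(v\cdot\nabla)E\,d(x,z)=0.
\]
\end{lemma}

\begin{proof}
In $\Omega_j$ we have $\dv(\rho(v\cdot E)v+PE)=\rho\,v\cdot(v\cdot\nabla)E$. By the divergence theorem, the integral over $\Omega_j$ equals $\int_{\p\Omega_j}PE\cdot\nu\,dS$. The two contributions of each interface cancel. On a rigid horizontal boundary $E\cdot\nu=0$, and on a free surface $P=0$.
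\end{proof}

\section{On the Bernoulli surfaces of a sheared current}\label{S3}

In this section we show that the level surfaces of $B$ are flat wherever the speed of the current varies. The argument uses no dynamic boundary condition, so we work with a complete solution in an arbitrary open set $\Omega$. Let $\Pi_b:=[z=b]$. We call a height $b$ \emph{undisturbed} if
\[
\Pi_b\subset\Omega,\qquad\text{and}\qquad v=V(b),\quad p=0\quad\text{on $\Pi_b$.}
\]

\begin{lemma}\label{L:cl}
Let $(v,p)$ be a complete solution in $\Omega$.
\begin{itemize}
\item[$(i)$] Let $\ell$ be a straight line with direction $c\neq0$. If $\ell$ meets $\Omega$ and $v=c$ on $\ell\cap\Omega$, then $\ell\subset\Omega$.
\item[$(ii)$] If $b$ is a limit of undisturbed heights, $V(b)\neq0$, and $\Pi_b\setminus\Omega$ is bounded, then $b$ is undisturbed.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X_0\in\ell\cap\Omega$. We have $\Phi_t(X_0)=X_0+tc$ on the component of the open set $\{t:X_0+tc\in\Omega\}$ that contains $0$. At a finite endpoint of this component the equality would persist by continuity, which is impossible as $\Phi_t(X_0)\in\Omega$. This proves $(i)$. In $(ii)$, continuity gives $v=V(b)$ and $p=0$ on $\Pi_b\cap\Omega$, and we apply $(i)$ to all lines in $\Pi_b$ with direction $V(b)$.
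\end{proof}

\begin{thm}\label{T:B}
Let $(v,p)$ be a complete solution in an open set $\Omega$ which contains
\[
Q:=[|x|\geq R_0]\times J,\qquad J:=[b_0-2\delta,b_0+2\delta],
\]
where $R_0,\delta>0$. Let $V$ be a current such that $V\cdot V'$ has no zero in $J$, and assume that \eqref{L1} and \eqref{L2} hold on $Q$. Then $b_0$ is undisturbed.
\end{thm}

\begin{proof}
We set $f:=|v-V|+|p|$, $\ov B(z):=|V(z)|^2/2$, and $J':=[b_0-\delta,b_0+\delta]$. We choose $\mu>0$ such that $|\ov B'|\geq2\mu$ on $J$.\medskip

\noindent{\em Step 1: The Bernoulli surfaces near infinity.}
Since $V\times\rot V=\ov B'e_3$, it follows from \eqref{L1} and \eqref{Ber} that there is $R_1>R_0$ with
\[
|B-\ov B|\leq\mu\delta\quad\text{and}\quad|\p_zB-\ov B'|\leq\mu\qquad\text{on $Q_1:=[|x|\geq R_1]\times J$.}
\]
For $b\in J'$ and $|x|\geq R_1$, the equation $B(x,z)=\ov B(b)$ therefore has exactly one solution $z=Z_b(x)$ in $J$, and this solution is an interior point of $J$. It is of class $C^1$ in $(x,b)$, with $\p_bZ_b=\ov B'(b)/\p_zB\geq1/C$. Let $\Sigma_b\subset Q_1$ denote the graph of $Z_b$. Since $\Sigma_b$ does not meet the top or the bottom of $Q_1$, an integral curve of $v$ or of $\omega$ that starts on $\Sigma_b$ remains on $\Sigma_b$ as long as $|x|\geq R_1$.

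On $\Sigma_b$ we have $2\mu|z-b|\leq|\ov B(z)-\ov B(b)|=|\ov B(z)-B|\leq Cf$, and hence
\begin{equation}\label{B1}
|z-b|+|v-V(b)|\leq Cf\qquad\text{on $\Sigma_b$.}
\end{equation}
Together with \eqref{L1} this yields
\begin{equation}\label{B2}
z\to b,\qquad v\to V(b),\qquad\omega\to(\rot V)(b)\qquad\text{as $|x|\to\infty$ on $\Sigma_b$.}
\end{equation}
If $f\in L_2(Q)$, the lower bound for $\p_bZ_b$ gives
\[
\int_{J'}\int_{|x|\geq R_1}f^2(x,Z_b(x))\,dx\,db\leq C\int_{Q_1}f^2\,d(x,z)<\infty.
\]
In view of \eqref{L2}, almost every $b\in J'$ thus satisfies
\begin{equation}\label{B3}
\int_{|x|\geq R_1}f^2(x,Z_b(x))\,dx<\infty\qquad\text{or}\qquad f\leq C|x|^{-\lambda}\quad\text{on $\Sigma_b$.}
\end{equation}
We fix such a $b$ and set $c:=V(b)$ and $w:=(\rot V)(b)$. These vectors are horizontal. They are linearly independent because $c\times w=\ov B'(b)e_3$. After a rotation about the vertical axis we may assume that $c=|c|e_1$, and then $w_2\neq0$.\medskip

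\noindent{\em Step 2: One straight streamline.}
Let $\pi(x,z):=x$, and identify horizontal vectors with their projections. We choose $k>0$ such that
\begin{equation}\label{B4}
|tc+sw|\geq2k(|t|+|s|)\qquad\text{for all $t,s\in\R$.}
\end{equation}
By \eqref{B2} there is $R_2\geq R_1$ with
\begin{equation}\label{B5}
|v-c|\leq k\quad\text{and}\quad|\omega-w|\leq k\qquad\text{on $\Sigma_b\cap[|x|\geq R_2]$.}
\end{equation}
Set $A:=R_2/k$, so that $|Aw|\geq2R_2$. By Peano's theorem there is a solution to $\gamma'=\omega(\gamma)$, maximally extended to the right of $A$, such that $\gamma(A)$ is the point of $\Sigma_b$ above $Aw$. As long as $|\pi\gamma|\geq R_2$, this curve stays on $\Sigma_b$, and \eqref{B4}--\eqref{B5} give
\[
|\pi\gamma(s)-sw|\leq k(s-A),\qquad\text{hence}\qquad|\pi\gamma(s)|\geq k(s+A)\geq2R_2.
\]
By continuity these bounds hold throughout. On bounded parameter intervals $\gamma$ thus stays in a compact subset of $\Omega$, so it is defined on $[A,\infty)$. The same argument, applied to the streamlines $X(t,s):=\Phi_t(\gamma(s))$, shows that
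\begin{equation}\label{B6}
X(t,s)\in\Sigma_b\quad\text{and}\quad|\pi X(t,s)|\geq k(|t|+s+A)\qquad\text{for $t\in\R$, $s\geq A$.}
\end{equation}
By \eqref{B2}, \eqref{B6}, and Proposition~\ref{P:K}~$(ii)$, the function $K$ from \eqref{K} is constant on $[A,\infty)$. We claim that $K=0$.

If the second alternative in \eqref{B3} holds, then \eqref{B1} and \eqref{B6} yield $K(s)\leq Cs^{1-2\lambda}$, which tends to zero as $s\to\infty$. Suppose now that the first alternative holds, and let $Y:=\pi X$. Proposition~\ref{P:K}~$(i)$ and \eqref{B5} show that $|\p_tY-c|\leq k$ and $|\p_sY-w|\leq k$ on the convex set $\R\times[A,\infty)$. With \eqref{B4} we obtain
\[
|Y(t,s)-Y(t',s')|\geq k(|t-t'|+|s-s'|).
\]
Hence $Y$ is injective and $|\det DY|\geq k^2$. A change of variables and \eqref{B1} lead to
\[
\int_A^\infty K(s)\,ds\leq\frac{C}{k^2}\int_{|x|\geq R_1}f^2(x,Z_b(x))\,dx<\infty,
\]
and again $K=0$.

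The streamline $X(\cdot,A)$ is therefore a straight line on which $v=c$. By \eqref{B2} its height is $b$.\medskip

\noindent{\em Step 3: Continuation across the plane.}
Let $\ell_y:=\R\times\{y\}\times\{b\}$ and
\[
S:=\{y\in\R\,:\,\text{$\ell_y\subset\Omega$ and $v=c$ on $\ell_y$}\}.
\]
This set is nonempty by Step 2. It is closed by the continuity of $v$ and Lemma~\ref{L:cl}~$(i)$. If $y\in S$, then $B$, and hence $p$, is constant on $\ell_y$. By \eqref{L1} we have $p=0$ and $B=\ov B(b)$ on $\ell_y$.

We now show that $S$ is open. Let $y\in S$. Apart from a bounded segment, the line $\ell_y$ lies in $Q$. There are thus $r\in(0,\delta)$ and $M_0>0$ such that the closed tube of radius $r$ around $\ell_y$ is contained in $\Omega$ and $|\omega|\leq M_0$ on this tube. Since $\omega\to w$ along $\ell_y$, we may pick $X_0\in\ell_y$ with $\omega_2(X_0)\neq0$. Let $\gamma:[-s_0,s_0]\to\Omega$ solve $\gamma'=\omega(\gamma)$ with $\gamma(0)=X_0$, where $0<s_0<r/M_0$, and set $X(t,s):=\Phi_t(\gamma(s))$. From $\p_sX=\omega(X)$ we infer that $X$ does not leave the tube and that
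\[
|X(t,s)-X_0-tc|\leq M_0|s|\qquad\text{for $t\in\R$, $|s|\leq s_0$.}
\]
For large $|t|$ we thus have $X(t,s)\in Q_1$, and in fact $X(t,s)\in\Sigma_b$ because $B(X)=\ov B(b)$. By \eqref{B2}, Proposition~\ref{P:K}~$(ii)$ applies and gives $K(s)=K(0)=0$. As in Step 2, each $X(\cdot,s)$ is a straight line at height $b$ on which $v=c$. This means that $\gamma_2(s)\in S$ for $|s|\leq s_0$. Since $\gamma_2(0)=y$ and $\gamma_2'(0)\neq0$, the set $S$ contains a neighbourhood of $y$.

We conclude that $S=\R$, so $b$ is undisturbed. This holds for almost every $b\in J'$, and Lemma~\ref{L:cl}~$(ii)$ gives the claim for $b_0$.
\end{proof}

\begin{rem}
The inclusion $\Pi_{b_0}\subset\Omega$ is part of the conclusion. Hence, if a bounded obstacle meets a height where $V\cdot V'\neq0$, then no complete flow past it satisfies \eqref{L1}--\eqref{L2}. This is a nonperturbative counterpart of the trailing vorticity found in \cite{HM55,Li56}.
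\end{rem}

\section{The homogeneous problem with and without surface tension}\label{S4}

Let $(v,p)$ be a localized solution to \eqref{P} and assume \eqref{V}. The open set
\[
G:=\{b\in I\,:\,(V\cdot V')(b)\neq0\}
\]
is nonempty. By Lemma~\ref{L:glob} and Theorem~\ref{T:B}, all heights in $G$ are undisturbed. It remains to deal with the layers in which the current is uniform, and with the free surface.\medskip

\paragraph{\bf The uniform layers}
In these layers we use unique continuation from an undisturbed plane.

\begin{lemma}\label{L:uc}
Every height in $I\setminus\ov G$ is undisturbed.
\end{lemma}

\begin{proof}
Let $(z_1,z_2)$ be a component of $I\setminus\ov G$, and let $I_0$ be its closure in $I$. By \eqref{V} we have $V=c\neq0$ on $I_0$, and we may assume that $c=|c|e_1$. At least one of the endpoints $z_1,z_2$ belongs to $I$. Each endpoint that does is in $\ov G$, and so it is undisturbed by Lemma~\ref{L:cl}~$(ii)$. By the same lemma, the undisturbed heights form a closed subset of $I_0$. It suffices to prove that this subset is open in $I_0$.

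Let $\Omega_0$ be obtained from $\Omega$ by removing $[z<z_1]$ if $z_1\in I$, and by removing $[z>z_2]$ if $z_2\in I$. Undisturbed planes are unions of streamlines, so $\Omega_0$ is invariant under the flow. In $\Omega_0$ we have $v\to c$, $\omega\to0$, and $p\to0$ uniformly as $|x|\to\infty$. In the free surface case we use here that $\eta\to0$. Choose $R$ such that $|v-c|\leq|c|/4$ on $\Omega_0\cap[|x|\geq R]$.

Consider a streamline in $\Omega_0$ whose horizontal position satisfies $|x(0)|>2R$ and $x_1(0)\geq0$. For $t\geq0$, and as long as $|x|\geq R$, we have
\[
|x(t)|\geq|x(0)+tc|-\frac{t|c|}{4}\geq\frac{|x(0)|}{\sqrt2}+\frac{t|c|}{4}.
\]
Hence this bound holds for all $t\geq0$, and $|x(t)|\to\infty$ as $t\to\infty$. If $x_1(0)\leq0$, the same is true as $t\to-\infty$.

Let $O$ be the union of all streamlines in $\Omega_0$ that meet $[|x|>2R]$. This set is open in $\Omega_0$. Each of its streamlines escapes to horizontal infinity, so $v\neq0$ and $B=|c|^2/2$ on $O$. At an interior point of $O$, \eqref{Ber} gives $\omega=\alpha v$ for some $\alpha\in\R$. By Lemma~\ref{L:Cau} and the identity $v\circ\Phi_t=D\Phi_t\,v$, this relation holds with the same $\alpha$ along the entire streamline. Passing to infinity we find $\alpha=0$. Thus $\omega=0$ in the interior of $O$.

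Now let $b\in I_0$ be undisturbed. Then $\Pi_b\subset O$. Suppose that $b<z_2$. Since $O$ is open in $\Omega_0$ and contains $\Omega_0\cap[|x|>2R]$, compactness provides $r\in(0,z_2-b)$ with $[b\leq z<b+r]\subset O$. In this slab $v-c$ is solenoidal and irrotational, and it vanishes on $\Pi_b$. Its extension by zero to $[z<b+r]$ is solenoidal and irrotational in the sense of distributions. The extension is therefore harmonic, and so it vanishes identically. Hence $v=c$ and $p=B-|v|^2/2=0$ in the slab. If $b>z_1$, we argue in the same way below $\Pi_b$.
\end{proof}

\paragraph{\bf The free surface}
The dynamic condition \eqref{P2} enters only in the last step of the proof of our first main result.

\begin{proof}[Proof of Theorem~\ref{MT1}]
The set $G\cup(I\setminus\ov G)$ is dense in $I$ and consists of undisturbed heights. In the rigid case we get $v=V$ and $p=0$ by continuity.

In the free surface case we get $\eta\geq0$, together with $v=V$ and $p=0$ for $z\leq0$. Let $\chi\in C_0^\infty(\R^2,[0,1])$ be equal to $1$ on the unit disc, and set $\chi_R:=\chi(\cdot/R)$. The vertical component of the Euler equations reads $\dv(v_3v+pe_3)=0$. We multiply it by $\chi_R$ and integrate over $[z_0<z<\eta(x)]$, with some $z_0\in I$, to obtain
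\[
\int_{\R^2}p(x,\eta(x))\chi_R\,dx=\int_{\R^2}\int_0^{\eta(x)}v_3\,(v_1,v_2)\cdot\nabla\chi_R\,dz\,dx.
\]
We insert \eqref{P2} and integrate the curvature term by parts. The velocity is bounded on $[0<z<\eta(x)]$, and $\|\nabla\chi_R\|_2$ does not depend on $R$. Hence
\[
g\int_{\R^2}\eta\chi_R\,dx\leq C\int_{\R^2}(\eta+\sigma|\nabla\eta|)|\nabla\chi_R|\,dx\leq C\big\|\eta+\sigma|\nabla\eta|\big\|_{L_2([|x|>R])}.
\]
The right-hand side tends to zero as $R\to\infty$. Since $\eta\geq0$, we conclude that $\eta=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{MC}]
If $|U|$ is constant on an interval, then so is $U$. Hence \eqref{V} holds unless $U$ is constant or vanishes on an interval, and Theorem~\ref{MT1} gives the necessity.

By \cite{Ga19} there is a nonzero steady Euler flow $v_*\in C_0^\infty(\R^3,\R^3)$. Its pressure $p_*$ can be normalized to have compact support. If $U$ vanishes on an interval, we translate and rescale $(v_*,p_*)$ so that its support lies in the corresponding slab. Then $(V+v_*,p_*)$ is a nontrivial localized solution.

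By \cite{FB74}, applied with a H\"older continuous vorticity function, there are steady vortex rings of class $C^1$ whose vorticity is nonzero and compactly supported, and whose velocity tends to a nonzero constant vector at infinity. By rotating and scaling, this vector can be prescribed. The Biot--Savart law and Bernoulli's law give $|v-V|+|p|=O(|(x,z)|^{-3})$. This covers the case where $U$ is a nonzero constant.
\end{proof}

\begin{rem}\label{R:Sob}
Let $I$ be bounded, and consider a solution to \eqref{P} with $v-V\in H^3(\Omega)$ and, in the free surface case, $\eta\in H^4(\R^2)$. Such a solution is localized, after a constant is added to $p$ in the rigid case. By Sobolev's embedding, only the conditions on $p$ need to be checked. The Euler equations give
\[
|\nabla p|\leq C\big(|v-V|+|\nabla(v-V)|\big)\in L_2(\Omega)\cap L_\infty(\Omega).
\]
It is therefore enough to show that $p\in L_2(\Omega)$. In the free surface case this follows from \eqref{P2} by integrating $\p_zp$ downwards. In a channel, the horizontal momentum equations give
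\[
\nabla\int_Ip\,dz=-\dv T,\qquad T_{ik}:=\int_I(v_iv_k-V_iV_k)\,dz\in L_2(\R^2),\quad i,k\in\{1,2\}.
\]
Up to a constant, $\int_Ip\,dz$ is thus a sum of double Riesz transforms of $L_2$-functions. Poincar\'e's inequality in $z$ completes the argument.
\end{rem}

\section{The stratified problem without surface tension}\label{S5}

Throughout this section the hypotheses of Theorem~\ref{MT2} are in force. The equations \eqref{S} are unchanged when $v$ is replaced by $-v$ in a single layer. We may thus assume that $\inf v_1>0$. We set
\[
\Omega:=\bigcup_{j=1}^N\Omega_j,\qquad m(x_1):=(1+|x_1|)^{-1-\e},\qquad n(z):=(1+|z|)^{-1/2-\e},
\]
and we omit the index $j$ of $U_j$, $\ov\rho_j$, and $\ov P_j$.\medskip

\paragraph{\bf The upstream labels}
By Lemma~\ref{L:glob}, every streamline in $\Omega_j$ is the graph of a function $\xi=(x_2,z)$ of $x_1\in\R$. It solves
\begin{equation}\label{ODE}
\xi'=F(x_1,\xi),\qquad F:=\frac{(v_2,v_3)}{v_1},\qquad|F|+|\p_\xi F|\leq Cm(x_1),
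\end{equation}
where the bound follows from \eqref{SD}. Hence $\xi$ has a limit $(a,b)\in\R^2$ as $x_1\to-\infty$, with $h_{j-1}\leq b\leq h_j$, and
\begin{equation}\label{LAB}
|\xi(x_1)-(a,b)|\leq C\int_{-\infty}^{x_1}m(\tau)\,d\tau\leq C.
\end{equation}
We regard the upstream height $b$ as a function on $\Omega_j$. It is constant along streamlines, and it is continuous because the convergence in \eqref{LAB} is uniform.

Since $\dv(\rho v)=0$, transport along streamlines from one cross section $[x_1={\rm const}]$ of $\Omega_j$ to another preserves the measure $\rho v_1\,dx_2\,dz$. The phrase ``almost every streamline'' refers to this measure. We denote the derivative along the flow by a dot, so that $\dot\Psi=v\cdot\nabla\Psi$ if $\Psi$ is of class $C^1$. Let $\Psi$ be continuous in $\Omega$ and continuously differentiable along streamlines. Fubini's theorem shows that
\begin{equation}\label{TR}
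\int_\Omega\rho\dot\Psi\,d(x,z)=0\qquad\text{if $\dot\Psi\in L_1(\Omega)$ and $\Psi\to0$ at both ends of almost every streamline.}
\end{equation}

Almost every streamline in $\Omega_j$ satisfies $h_{j-1}<b<h_j$. Indeed, by \eqref{LAB}, the streamlines with $|a|\leq L$ and $b\in\{h_{j-1},h_j\}$ meet the cross section at $x_1$ in a set whose area tends to zero as $x_1\to-\infty$.

Conversely, each $(a,b)\in\R\times(h_{j-1},h_j)$ is the label of exactly one streamline $\xi(\cdot\,;a,b)$ in $\Omega_j$. To see this, note that a fixed disc around $(a,b)$ is contained in all cross sections of $\Omega_j$ with $x_1\leq-L$ when $L$ is large. By \eqref{ODE}, the equation
\[
\xi(x_1)=(a,b)+\int_{-\infty}^{x_1}F(\tau,\xi(\tau))\,d\tau
\]
is, for large $L$, uniquely solvable on $(-\infty,-L]$ by the contraction principle, and the solution is of class $C^1$ with respect to $(a,b)$. It extends to $\R$ by Lemma~\ref{L:glob}. Gronwall's inequality and \eqref{ODE} give
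\begin{equation}\label{XA}
|\p_a\xi|\leq C.
\end{equation}

\paragraph{\bf A substitute for the velocity potential}
In each layer we define
\[
u:=v_1-U(b)\qquad\text{and}\qquad\varphi:=\int_{-\infty}^{x_1}\Big(\frac{|v|^2}{v_1}-U(b)\Big)\,d\tau.
\]
The integral is taken along the streamline through the given point, parametrized by its first coordinate. For a potential flow on a uniform current, $\varphi$ is the potential of the disturbance.

\begin{lemma}\label{L:phi}
The functions $u$ and $\varphi$ are continuous in $\Omega$, and:
\begin{itemize}
\item[$(i)$] $|u|\leq Cd$, $|\varphi|\leq Cn(z)$, and $\dot\varphi=uv_1+v_2^2+v_3^2$;
\item[$(ii)$] $\varphi\to0$ at both ends of almost every streamline.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{S}, the functions $\rho$ and $\rho|v|^2/2+P+g\rho z$ are constant along streamlines. Evaluating them at $x_1=-\infty$, we find
\begin{equation}\label{BS}
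\rho=\ov\rho(b),\qquad\frac{\rho}{2}|v|^2+P+g\rho z=\frac{\ov\rho(b)}{2}U^2(b)+\ov P(b)+g\ov\rho(b)b.
\end{equation}
Since $\ov P'=-g\ov\rho$, it follows that
\[
\frac{\rho}{2}\big(U^2(b)-|v|^2\big)=P-\ov P(z)+g\int_b^z\big(\ov\rho(b)-\ov\rho(s)\big)\,ds.
\]
As $\ov\rho$ is monotone, the integral is bounded in modulus by $|z-b||\rho-\ov\rho(z)|$, which is at most $Cd$ by \eqref{LAB}. Both $v_1$ and $U(b)$ are bounded below by $\inf v_1>0$, and therefore $|u|\leq Cd$. The integrand in the definition of $\varphi$ then satisfies
\begin{equation}\label{INT}
\Big|\frac{|v|^2}{v_1}-U(b)\Big|=\Big|u+\frac{v_2^2+v_3^2}{v_1}\Big|\leq Cd\leq Cm(x_1)n(z).
\end{equation}
Along a streamline $z$ varies by at most a fixed constant. This gives the continuity of $\varphi$ and the remaining claims in $(i)$.

For $(ii)$ we fix $b\in(h_{j-1},h_j)$ and set $X(x_1,a):=(x_1,\xi(x_1;a,b))$. In the following computation $v$, $\rho$, and $P$ are evaluated at $X$. Since $\p_{x_1}X=v/v_1$, the momentum equation gives
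\begin{align*}
\p_a(v\cdot\p_{x_1}X)-\p_{x_1}(v\cdot\p_aX)
&=\frac{1}{v_1}\Big(\p_a\frac{|v|^2}{2}-\big((v\cdot\nabla)v\big)\cdot\p_aX\Big)\\
&=\frac{1}{v_1}\Big(\p_a\frac{|v|^2}{2}+\frac{\p_aP}{\rho}+g\,\p_aX_3\Big).
\end{align*}
The last expression vanishes by \eqref{BS}. This is Kelvin's circulation theorem on the surface swept out by $X$. Integrating with respect to $x_1$, we get
\[
\p_a\int_{-R}^R\Big(\frac{|v|^2}{v_1}-U(b)\Big)\,dx_1=\Big[(v_2,v_3)\cdot\p_a\xi\Big]_{x_1=-R}^{x_1=R}.
\]
By \eqref{SD} and \eqref{XA}, the right-hand side tends to zero as $R\to\infty$, uniformly in $a$. Hence the limit of $\varphi(X(x_1,a))$ as $x_1\to+\infty$ does not depend on $a$. On the other hand, \eqref{FA}, \eqref{LAB}, \eqref{INT}, and dominated convergence show that this limit tends to zero as $a\to+\infty$. It is therefore zero. The limit as $x_1\to-\infty$ is zero by definition.
\end{proof}

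\paragraph{\bf The monotonicity formula}
For $y\in\R$ we introduce
\[
D(y):=\int_{\Omega\cap[x_2=y]}\rho\,(2v_2^2+v_3^2)\,dx_1\,dz,\qquad
M(y):=\int_{\Omega\cap[x_2=y]}\rho\,(\varphi-x_1u)v_2\,dx_1\,dz.
\]
Lemma~\ref{L:phi} and \eqref{SD} give
\begin{equation}\label{DOM}
|\varphi-x_1u|\leq Cn(z)\qquad\text{and}\qquad|u|+|v_2|+|v_3|\leq Cm(x_1)n(z).
\end{equation}
Both integrands are thus dominated by the integrable function $Cm(x_1)n^2(z)$. It follows that $D$ and $M$ are bounded and continuous. By \eqref{FA}, they tend to zero as $y\to+\infty$.

\begin{prop}\label{P:mon}
We have $M\in C^1(\R)$ and $M'=D$.
\end{prop}

\begin{proof}
Let $\Theta\in C_0^\infty(\R^2)$ be a function of $(x_2,z)$, and set $\Lambda:=\p_2\Theta$. Let $\chi\in C_0^\infty(\R,[0,1])$ be equal to $1$ on $[-1,1]$, and set $\psi(x_1):=x_1\chi(x_1/R)$. The field
\[
E:=(\psi\Lambda,-\psi'\Theta,0)
\]
is admissible in Lemma~\ref{L:lay}, so that $\int_\Omega\rho(v_1\dot E_1+v_2\dot E_2)\,d(x,z)=0$. Moreover, \eqref{TR} with $\Psi=U(b)E_1$ gives $\int_\Omega\rho U(b)\dot E_1\,d(x,z)=0$. Taking the difference, we obtain
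\[
\int_\Omega\rho\Big[u\big(v_1\psi'\Lambda+\psi\dot\Lambda\big)-v_2\big(v_1\psi''\Theta+\psi'v_2\Lambda+\psi'v_3\p_z\Theta\big)\Big]\,d(x,z)=0,
\]
where $\dot\Lambda=v_2\p_2\Lambda+v_3\p_z\Lambda$. We have $|\psi|\leq|x_1|$, $|\psi'|\leq C$, and $|\psi''|\leq C/R$. In view of \eqref{DOM} we may let $R\to\infty$, and we arrive at
\begin{equation}\label{I1}
\int_\Omega\rho\Big[(uv_1-v_2^2)\Lambda-v_2v_3\p_z\Theta+x_1u\dot\Lambda\Big]\,d(x,z)=0.
\end{equation}
The term $uv_1$ has no sign. To eliminate it we apply \eqref{TR} to $\Psi=\varphi\Lambda$, which is allowed by Lemma~\ref{L:phi}. The result is
\begin{equation}\label{I2}
\int_\Omega\rho\Big[(uv_1+v_2^2+v_3^2)\Lambda+\varphi\dot\Lambda\Big]\,d(x,z)=0.
\end{equation}
Subtracting \eqref{I1} from \eqref{I2} gives
\[
\int_\Omega\rho\Big[(2v_2^2+v_3^2)\Lambda+v_2v_3\p_z\Theta+(\varphi-x_1u)(v_2\p_2\Lambda+v_3\p_z\Lambda)\Big]\,d(x,z)=0.
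\]
We now take $\Theta=\theta(x_2)\chi(z/L)$ with $\theta\in C_0^\infty(\R)$. Letting $L\to\infty$ and using \eqref{DOM} once more, we find
\[
\int_\R(D\theta'+M\theta'')\,dy=0.
\]
Hence $M'=D-H$ in the sense of distributions, with a constant $H$. Since $D$ is continuous, $M$ is of class $C^1$. Finally,
\[
H=\int_y^{y+1}D(s)\,ds-M(y+1)+M(y),
\]
and the right-hand side tends to zero as $y\to+\infty$. Thus $H=0$.
\end{proof}

Our second main result now follows.

\begin{proof}[Proof of Theorem~\ref{MT2}]
By Proposition~\ref{P:mon}, the bounded function $M$ is nondecreasing and $D\in L_1(\R)$. We may therefore choose a sequence $y_k\to-\infty$ with $D(y_k)\to0$. We split the integral defining $M$ at $|x_1|=R$. The Cauchy--Schwarz inequality and \eqref{DOM} then give
\[
|M(y)|\leq C\big(R^{1/2}D(y)^{1/2}+R^{-\e}\big)\qquad\text{for all $R\geq1$.}
\]
It follows that $M(y_k)\to0$. As $M$ is monotone and also tends to zero at $+\infty$, it vanishes identically. Hence $D=0$, that is $v_2=v_3=0$.

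The equations \eqref{S} now give $\p_1v_1=\p_1\rho=\p_1P=0$ in each layer, and $\p_1\eta_j=0$ for all $j$. Letting $x_1\to-\infty$, we conclude that $\eta_j=0$ and $d=0$.
\end{proof}

\end{document}
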